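\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\new}{new}
\newcommand{\bT}{\mathbf T}
\newcommand{\bO}{\mathbf\Omega}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\rsc}{\mathrm{sc}}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Twisted transfer in positive characteristic]
{On twisted endoscopic transfer in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
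The twisted splitting invariant of Kottwitz and Shelstad yields twisted
transfer factors over every local field. We show that in characteristic $p$,
the case $p=2$ included, these factors are limits of the ones in
characteristic $0$. From this we deduce, for every $p$, the twisted fundamental
lemma for the whole spherical Hecke algebra. We also reduce smooth transfer in
characteristic $p$ to a counting statement in characteristic $0$. This gives
smooth transfer, again for every $p$, for twisted $GL(N)$ and for quasi-split
symplectic, odd orthogonal and unitary groups.
\end{abstract}

\maketitle

\section{Introduction}

Kottwitz and Shelstad \cite{KS2} have used a twisted splitting invariant to
replace the term $\Delta_I$ in the transfer factors of \cite{KS} by a new term
$\Delta_I^{\new}$. Their main result \cite[Proposition 3.5.2]{KS2} says that, in
characteristic $0$, the replacement multiplies the transfer factor by
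\[
\prod_\beta \sgn_{F_\beta/F_{\pm\beta}}(2),\tag{$*$}
\]
where $\beta$ runs over the symmetric Galois orbits of divisible restricted roots
coming from the endoscopic group. Waldspurger had found this sign to be
necessary for smooth matching. The merit of $\Delta_I^{\new}$ is that it is
still defined in characteristic $2$, where $(*)$ is meaningless. But \cite{KS2}
leaves open whether the resulting factors are then the right ones.

We take up this question in the setting of \cite[5.5]{KS2}, so that $G$ is
quasi-split and $\theta$ preserves a splitting. Let $F$ be a local field of
characteristic $p$. With no restriction on $p$ we will prove the following.
\begin{enumerate}
\item The transfer factors over $F$ are limits of those over $p$-adic fields
approaching $F$ (Theorem \ref{thm.lim}). This carries the comparison of
\cite{KS2} into characteristic $2$: the factor built from $\Delta_I^{\new}$ is
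the limit of Waldspurger's corrected factors, while the uncorrected ones need
not have a limit.
\item With these factors the twisted fundamental lemma holds over $F$, for all
unramified endoscopic data and all spherical functions (Theorem \ref{thm.FL}).
\item \emph{Every} test function has a smooth transfer to every elliptic
endoscopic group when $G$ is $GL(N)$ or $\Res_{E/F}GL(N)$ with the twist of
transpose-inverse type. The same holds in standard endoscopy for quasi-split
$Sp(2N)$, $SO(2N+1)$ and $U(N)$ (Theorem \ref{thm.class}).
\end{enumerate}
In particular (3) covers $GL(2N+1)$ in characteristic $2$, the basic example
for which $\Delta_I^{\new}$ was designed. In that example even the statement
needs care. One element of the endoscopic group can be the norm of uncountably many
twisted conjugacy classes, and the usual sum of orbital integrals has to become
an integral.

The closest earlier work is that of Bartling and Ito \cite{BI}. They use close
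fields and affine Springer fibers to prove the standard and the base change
fundamental lemmas for all $p$, and they suggest that their method should extend
to twisted endoscopy. For large $p$ the standard lemma was known from \cite{CCH}
and \cite{Wa}. The use of close fields for such purposes goes back to Kazhdan
\cite{K2} and to Henniart and Lemaire; see \cite{HL}. Our input for (2) is the
theorem of Lemaire, M\oe glin and Waldspurger \cite{LMW,LW} in characteristic
$0$, and the passage to close fields is already envisaged in \cite[1.3]{LMW}.
The cases of smooth transfer in characteristic $p$ that we know of are $SL(2)$
\cite{La}, base change and automorphic induction for $GL(N)$ \cite{HL}, and
results for large $p$ such as \cite{GH}.

Smooth transfer is harder than the fundamental lemma, because the function on the
endoscopic group is not given in advance. Its level might grow without bound as
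the $p$-adic fields approach $F$. Depth estimates of the kind used in \cite{GV}
require $p$ to be large. We will show that no depth estimate is needed: it
suffices to bound the \emph{number} of Bernstein components that occur (Theorem
\ref{thm.crit}). For classical groups such a bound follows from the work of Arthur
\cite{A} and Mok \cite{Mok}. We expect it to hold for all $G$, but we have not
proved this, and smooth transfer for general $G$ remains open.

Section \ref{sec.def} sets up transfer in arbitrary characteristic, and section
\ref{sec.close} compares close fields. The fundamental lemma is proved in section
\ref{sec.FL} and smooth transfer in section \ref{sec.sm}. An appendix supplies a
form of Howe's finiteness theorem that is uniform in the field.

\section{Definition of transfer in arbitrary characteristic}\label{sec.def}

\subsection{Notation}
In this section $F$ is any nonarchimedean local field, with separable closure
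$\bar F$, Galois group $\Gamma$ and Weil group $W_F$. Let $G$ be a quasi-split
connected reductive group with $F$-splitting $(\mathbf B,\bT,\{X_\alpha\})$ and
Weyl group $\bO$. Let $\theta$ be an $F$-automorphism of finite order preserving
the splitting. We fix $\mathbf a\in H^1(W_F,Z(\hat G))$, with associated
quasicharacter $\omega$, and endoscopic data $(H,\mathcal H,s,\xi)$ for
$(G,\theta,\mathbf a)$. We assume that $\mathcal H={}^LH$, as we may in all our
applications. The Langlands correspondence for tori has its classical
normalization.

Put $\bT_\theta=\bT/(1-\theta)\bT$ and $\fc_G=\bT_\theta/\bO^\theta$, and write
$t\mapsto\bar t$ for the map $\bT\to\bT_\theta$. The function
\[
D_G(t)=\det(1-\Ad(t)\theta;\ \mathfrak g/\mathfrak t)
\]
is a product of factors $1\pm N\alpha(t)$, where $N\alpha$ is the sum of the
$\theta$-orbit of the root $\alpha$. It descends to $\fc_G$. Let
$\bT'_\theta$ be the open set of points of $\bT_\theta$ at which $D_G\ne0$ and
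the stabilizer in $\bO^\theta$ is trivial. We write $\bT'$ for its preimage in
$\bT$ and $\fc'_G$ for its image in $\fc_G$.

\subsection{The twisted characteristic map}
Over a field the next lemma is essentially known; see \cite{XZ}. We need it
over a ring.

\begin{lemma}\label{lem.pi}
The map $\bT\to\fc_G$ extends to a morphism $\pi_G:G\to\fc_G$ invariant under
$\theta$-conjugation. Put $G'=\pi_G^{-1}(\fc'_G)$. Then $\pi_G$ is smooth on
$G'$, and
\[
(y,t)\mapsto(y^{-1}t\theta(y),\bar t\,)
\]
makes $G_{\rsc}\times\bT'$ a $\bT_{\rsc}$-torsor over
$G'\times_{\fc_G}\bT'_\theta$. For split $G$ all this holds over $\mathbb Z$,
compatibly with the automorphisms that preserve the splitting and commute with
$\theta$.
\end{lemma}

\begin{proof}
By descent we may take $G$ split over $\mathbb Z$. Let $Y$ be the quotient of
$G_{\rsc}\times\bT'$ by the action $u(y,t)=(uy,ut\theta(u)^{-1})$ of
$\bT_{\rsc}$. The map $Y\to G$ is \'etale, because $D_G$ is invertible on $\bT'$.
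So an invariant function on $G$ is determined by its restriction to $\bT$. For a
dominant $\theta$-fixed weight $\lambda$, let $\theta$ act on the Weyl module
$V_\lambda$ so as to fix the highest weight vector. The functions
$\tr(g\theta;V_\lambda)$ are invariant, and by triangularity their restrictions
form a basis of $\mathbb Z[X^*(\bT)^\theta]^{\bO^\theta}$. This gives $\pi_G$.

Now consider geometric points. Every element of $G$ is $\theta$-conjugate to an
element $tu$ of $\mathbf B$, with $u$ unipotent \cite[7.2]{St}. We have
$\pi_G(tu)=\pi_G(t)$, and $tu$ is $\theta$-conjugate to $t$ if $D_G(t)\neq0$.
Hence $Y$ has image $G'$.

Suppose that $t$ and $y^{-1}t\theta(y)$ both lie in $\bT'$. Since $Y\to G$ is
\'etale, $\bT^\theta$ has finite index in the $\theta$-centralizer of each. So $y$
normalizes the maximal subtorus of $\bT^\theta$. That torus contains the image of
the regular cocharacter $2\rho^\vee$. Therefore $y$ normalizes $\bT$, and its image
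in $\bO$ is then fixed by $\theta$.

The group $\bO^\theta$ acts freely on $Y$, through the $\theta$-fixed lifts of
\cite[2.2]{KS2}, and we have just shown that $Y\to G'$ is a torsor for this action.
The equivariant map $Y\to\bT'_\theta$ identifies it with the pullback of the torsor
$\bT'_\theta\to\fc'_G$. Finally $Y\to\bT'_\theta$ is smooth, because the kernel of
$\bT\to\bT_\theta$ is a torus.
\end{proof}

The same notation applies to $H$, with the trivial automorphism. The endoscopic
data identify the maximal torus of $H$ with $\bT_\theta$ over $\bar F$, and its
Weyl group with a subgroup of $\bO^\theta$. There results a finite $F$-morphism
$\fc_H\to\fc_G$. Departing from the notation for $G$, we write $\fc'_H$ and $H'$ for
the preimages of $\fc'_G$. The elements of $H'$ are strongly regular. We call
$\gamma\in H'(F)$ and $\delta\in G'(F)$ \emph{related} if they have the same image
in $\fc_G$. In characteristic $0$ this means that $\gamma$ is a norm of $\delta$.

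\subsection{Review of the transfer factors}\label{sub.Delta}
Let $\gamma,\delta$ be related. Choose $\gamma^*\in\bT_\theta(\bar F)$ over
$\pi_H(\gamma)$. For $\sigma\in\Gamma$ there is a unique
$\omega_T(\sigma)\in\bO^\theta$ such that $\sigma_T=\omega_T(\sigma)\sigma_{\bT}$
fixes $\gamma^*$. Let $T$ be $\bT$ with this Galois action. Choose $a$-data and
$\chi$-data for its restricted roots as in \cite{KS}, and regard the $a$-data as
$\theta$-invariant $a$-data for the roots of $T$. The twisted splitting invariant is
built from the cocycle
\[
m(\sigma)=\Bigl(\prod_{\alpha>0,\ \sigma_T^{-1}\alpha<0}
a_\alpha^{\alpha^\vee}\Bigr)\,n(\omega_T(\sigma))
\]
in the normalizer of $\bT_{\rsc}$, where $n(\cdot)$ is the lift given by the
splitting. This cocycle is fixed by $\theta$ \cite[2.2]{KS2}.

By Lemma \ref{lem.pi} we can choose $y\in G_{\rsc}(\bar F)$ such that
$t=y\delta\theta(y)^{-1}$ lies in $\bT$ and $\bar t=\gamma^*$. Then
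$y\sigma(y)^{-1}$ lifts $\omega_T(\sigma)$, so
\[
V(\sigma)=m(\sigma)\sigma(y)y^{-1}
\]
is a cocycle in $T_{\rsc}$. Since $\theta$ fixes $m(\sigma)$, we have
$t^{-1}\sigma_T(t)=(1-\theta)V(\sigma)$. Thus $(V,t)$ is a $1$-hypercocycle in the
complex $T_{\rsc}\xrightarrow{1-\theta}T$.

On the dual side \cite[5.3]{KS} provides a class
$A\in H^1(W_F,\hat T\to\hat T_{\mathrm{ad}})$. It is given by explicit formulas on
$W_F$ in terms of $s$, $\xi$, $\omega_T$ and the $\chi$-data. We put
\begin{equation}\label{eq.Delta}
\Delta(\gamma,\delta)=\Delta_{II}\,\langle(V,t),A\rangle^{-1}.
\end{equation}
The pairing is that of \cite[A.3]{KS}. It is constructed from local class field
theory, and so is available in every characteristic. The term $\Delta_{II}$ of
\cite[4.3]{KS} is a product, over the Galois orbits of restricted roots $\beta$, of
values $\chi_\beta(u_\beta)$. Here $u_\beta\in F_\beta^\times$ is a monomial in
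$a_\beta$ and in factors $N\alpha(t)\pm1$ of $D_G(t)$. Which monomial occurs depends
only on $s$ and $\beta$.

Suppose that $h\in G_{\rsc}^\theta(\bar F)$ carries $T$ to a $\theta$-admissible
$F$-torus of $G$, as in \cite[2.2]{KS2}, and put $g=hy$. Then
\[
hV(\sigma)h^{-1}=\bigl(hm(\sigma)\sigma(h)^{-1}\bigr)
\bigl(g\sigma(g)^{-1}\bigr)^{-1}.
\]
The first factor defines the twisted splitting invariant, and the second is the
cocycle entering $\Delta_{III}$. So the pairing in \eqref{eq.Delta} is
$\Delta_I^{\new}\Delta_{III}$, and $\Delta$ is the factor $\Delta'_0$ of
\cite[5.5]{KS2} with $\Delta_{IV}$ omitted. The arrangement \eqref{eq.Delta} is taken
from \cite[I.2.2, I.6.3]{MW}. For us its advantage is that it avoids the group
$G^\theta_{\rsc}$, which need not be smooth in characteristic $2$.

In characteristic $0$ it is known that $\Delta$ is independent of all choices. In
characteristic $p$ this, and the local constancy of $\Delta(\gamma,\cdot)$, will
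follow from Theorem \ref{thm.lim}.

\subsection{Definition of matching functions}
A basis $\{x_i\}$ of $X^*(\bT_\theta)$ gives a form $\eta=\bigwedge dx_i/x_i$ that is
canonical up to sign. Its square descends to $\fc'_G$ and $\fc'_H$ and defines
measures on their $F$-points. Fix Haar measures on $G(F)$ and $H(F)$. Dividing them
by $|\eta|$, as in \cite{FLN}, we get measures $\mu$ on the fibers of the smooth maps
$\pi_G$ and $\pi_H$. For $\gamma\in H'(F)$, $f\in C_c^\infty(G(F))$ and
$f^H\in C_c^\infty(H(F))$ we put
\begin{align*}
I(\gamma,f)&=|D_G(\gamma)|^{-1/2}\int_{\delta\text{ related to }\gamma}
\Delta(\gamma,\delta)f(\delta)\,d\mu(\delta),\\
S(\gamma,f^H)&=|D_H(\gamma)|^{-1/2}\int_{\pi_H(\gamma')=\pi_H(\gamma)}
f^H(\gamma')\,d\mu(\gamma').
\end{align*}
We call $f^H$ a \emph{transfer} of $f$ if $S(\gamma,f^H)=I(\gamma,f)$ for all
$\gamma\in H'(F)$.

By the Weyl integration formula, $S(\gamma,f^H)$ is $|D_H(\gamma)|^{1/2}$ times the
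usual stable orbital integral, the centralizer being given the measure $|\eta|$.

In characteristic $0$ the integral $I$ is also the usual one. There each fiber is a
finite union of $\theta$-conjugacy classes, and
$\Delta(\gamma,g^{-1}\delta\theta(g))=\omega(g)\Delta(\gamma,\delta)$
\cite[5.4]{KS2}. Give $T^\theta(F)$ the measure corresponding to $|\eta|$ under
the isomorphism $\mathfrak t^\theta\to\mathfrak t_\theta$. The determinant of
$1-\Ad(t)\theta$ on $\mathfrak g/\mathfrak t^\theta$ has absolute value
$d_\theta|D_G(t)|$, where $d_\theta=|\det(1-\theta;\mathfrak t/\mathfrak t^\theta)|$.
Hence
\begin{equation}\label{eq.usual}
I(\gamma,f)=d_\theta|D_G(\gamma)|^{1/2}\sum_\delta\Delta(\gamma,\delta)
\int_{T^\theta(F)\backslash G(F)}\omega(g)f(g^{-1}\delta\theta(g))\,d\dot g,
\end{equation}
which is the endoscopic orbital integral of \cite[1.4]{LMW}.

\begin{remark}
The same calculation works when the characteristic is prime to the order of $\theta$,
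but not in general. Take $GL(2N+1)$ with its outer automorphism, in characteristic
$2$. The class of $\det\delta$ in the uncountable group $F^\times/F^{\times2}$ is
invariant under $\theta$-conjugation. Multiplying $\delta$ by scalars changes this
class arbitrarily and does not change $\pi_G(\delta)$. So a nonempty fiber contains
uncountably many $\theta$-conjugacy classes.
\end{remark}

\section{Comparison of close local fields}\label{sec.close}

\subsection{Review of some results of Deligne}
From now on $F=\mathbb F_q((\varpi))$. Let $F_n$ be obtained from the unramified
extension of $\mathbb Q_p$ with residue field $\mathbb F_q$ by adjoining an $n$-th root
of $p$, also denoted by $\varpi$. All valuations satisfy $v(\varpi)=1$. We have
$\cO_{F_n}/\varpi^n\simeq\cO_F/\varpi^n$, and Deligne \cite{D} proves the following.
\begin{enumerate}
\item There are isomorphisms $W_F/I_F^n\simeq W_{F_n}/I_{F_n}^n$, where $I^n$ is the
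ramification group in the upper numbering. So a finite separable extension $E/F$
corresponds, for large $n$, to an extension $E_n/F_n$.
\item For fixed $E$ and $k$, and large $n$, there are compatible isomorphisms
\[
\cO_{E_n}/\varpi^k\simeq\cO_E/\varpi^k,\qquad
E_n^\times/(1+\varpi^k\cO_{E_n})\simeq E^\times/(1+\varpi^k\cO_E).
\]
They respect Galois actions, inclusions of fields and the reciprocity maps.
\end{enumerate}

Fix a nonprincipal ultrafilter on the positive integers. ``Almost all $n$'' will refer
to it. A sequence in $\mathbb N\cup\{\infty\}$ either has one finite value for almost
all $n$, or \emph{tends to infinity}, meaning that it exceeds any given constant for
almost all $n$.

Let $R_E$ be the ring of bounded sequences $x_n\in E_n$, two sequences being identified
if they agree for almost all $n$. The rings $\cO_E/\varpi^k$ are finite, so each
$x\in R_E$ has a limit $x_\infty\in E$. If $x_\infty\ne0$, then $x$ is a unit, and $x_n$
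corresponds to $x_\infty$ under the second isomorphism in (2) for almost all $n$. Thus
$R_E$ is local with residue field $E$, and Newton's method in the fields $E_n$ shows that
it is henselian. This is a variant of a ring of Li-Huerta \cite{LH}, which is also used in
\cite{BI}.

Put $R=R_F$ and $\bar R=\bigcup R_E$. For Galois $E/F$ the group $\Gal(E/F)$ acts on $R_E$
with invariants $R$, and it acts faithfully on the residue field. So $R_E/R$ is finite
\'etale and Galois. We will often use that points of smooth schemes lift from $F$ to $R$,
and from $\bar F$ to $\bar R$.

An $R$-scheme $X$ of finite presentation gives $F_n$-schemes $X_n$ for almost all $n$. If
$X$ is affine, then $X(R)$ is the set of bounded sequences $x_n\in X_n(F_n)$. We usually
write $X(F_n)$ for $X_n(F_n)$. Tori and quasi-split groups are described by Galois actions
on discrete data. So $G$, $\theta$ and $H$ extend to $R$, and Lemma \ref{lem.pi} holds over
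$R$. The data $\mathbf a$ and $\xi$, any $\chi$-data, and any continuous cocycle of $W_F$ in
a dual torus, all factor through some $W_F/I_F^k$. We transport them to $F_n$ by (1).

\subsection{Comparison of integrals}
Let $X$ be a smooth closed subscheme of an affine space over $R$. For functions $\phi_n$ on
$X(F_n)$ and $\phi$ on $X(F)$ we write $\phi_n\to\phi$ if, for each $x\in X(R)$, we have
$\phi_n(x_n)=\phi(x_\infty)$ for almost all $n$. We write $B_n(x,k)$ for the set of points
of $X(F_n)$ congruent to $x_n$ modulo $\varpi^k$, and define $B_\infty(x,k)\subset X(F)$ in
the same way. The characteristic functions of these balls converge in the sense just defined.

\begin{lemma}\label{lem.int}
Suppose that $\phi_n\to\phi$.
\begin{enumerate}
\item For each $x\in X(R)$ there is $k$ such that $\phi_n$ is constant on $B_n(x,k)$ for
almost all $n$, and $\phi$ is constant on $B_\infty(x,k)$.
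\item Let $\nu$ be a generator of the square of the canonical bundle of $X$. If the supports
of the $\phi_n$ are uniformly bounded, then $\int\phi_n|\nu|^{1/2}=\int\phi\,|\nu|^{1/2}$ for
almost all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $k_n\ge0$ be the least $k$ such that $\phi_n$ is constant on $B_n(x,k)$, or $\infty$
if there is none. If $k_n$ tends to infinity, choose $y_n\in B_n(x,\min(k_n-1,n))$ with
$\phi_n(y_n)\ne\phi_n(x_n)$. Then $y\in X(R)$ and $y_\infty=x_\infty$, a contradiction. The
statement about $\phi$ follows by lifting points.

(2) Given $x$, choose $\dim X$ of the coordinates in such a way that the tangent space at
$x_\infty$ is the graph of an integral linear map. For large $k$, Hensel's lemma shows that
these coordinates map $B_\infty(x,k)$ bijectively onto a ball of the same radius, with
$|\nu|^{1/2}$ having constant density. The bound on $k$ and the density are governed by the
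valuations of finitely many elements of $R$. So the same holds for $B_n(x,k)$, and the two
balls have the same volume, for almost all $n$.

Suppose that the supports consist of points with coordinates of valuation $\ge-l$. The set of
such points in $X(F)$ is compact. Partition it into finitely many balls $B_\infty(x^i,k_i)$ to
which (1) and the previous paragraph apply. For almost all $n$ the balls $B_n(x^i,k_i)$
partition the corresponding subset of $X(F_n)$. Indeed, a sequence of points covered twice, or
not at all, would have a limit with the same property. Now sum over $i$.
\end{proof}

Part (1) is local, so it applies to open subschemes of $X$ as well.

\subsection{Comparison of pairings}

\begin{lemma}\label{lem.pair}
Let $T\to U$ be a homomorphism of $F$-tori, extended to $R$. Let $z$ be a $1$-hypercocycle of
$\Gamma$ in $T(\bar R)\to U(\bar R)$, and let $A\in H^1(W_F,\hat U\to\hat T)$ have transports
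$A_n$. Then $\langle z_n,A_n\rangle=\langle z_\infty,A\rangle$ for almost all $n$.
\end{lemma}

\begin{proof}
Choose a finite Galois extension $E/F$ that splits both tori, such that $z$ is inflated from
$\Gal(E/F)$ and has values in $R_E$. Embed $T$ in $P=\Res_{E/F}T$ and form the pushout
$Q=(P\times U)/T$. This gives a map of complexes from $T\to U$ to $P\to Q$. We have
$\hat Q=\hat P\times_{\hat T}\hat U$, and $\hat P\to\hat T$ is surjective. Lifting the
$\hat T$-component of a hypercocycle, we see that $A$ comes from
$H^1(W_F,\hat Q\to\hat P)$.

The Galois module $P(R_E)$ is coinduced, so the image of $z$ is cohomologous to $(1,u)$ for some
$u\in Q(R)$. The pairing is functorial, and on such classes it is the Langlands pairing
\cite[4.3]{KS2}. We are therefore reduced to showing that
$\langle u_n,b_n\rangle=\langle u_\infty,b\rangle$ for $b\in H^1(W_F,\hat Q)$.

The quasicharacter of $Q(F)$ attached to $b$ extends to $Q(E)$. By functoriality of the
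Langlands correspondence we may then replace $Q$ by $\Res_{E/F}Q$, which is a product of copies
of $\Res_{E/F}\mathbb G_m$. For that torus the assertion is Deligne's compatibility with the
reciprocity maps.
\end{proof}

\subsection{Comparison of transfer factors}
Here is the main result of this section.

\begin{theorem}\label{thm.lim}
Let $\gamma\in H'(R)$ and $\delta\in G'(R)$ have the same image in $\fc_G(R)$. Whatever choices
are made in defining $\Delta(\gamma_\infty,\delta_\infty)$, we have
\[
\Delta(\gamma_n,\delta_n)=\Delta(\gamma_\infty,\delta_\infty)
\]
for almost all $n$. Consequently the factor $\Delta$ over $F$ is independent of the choices, and
is locally constant in $\delta$.
\end{theorem}

\begin{proof}
We lift the choices made in subsection \ref{sub.Delta}. Since $\bT'_\theta\to\fc'_H$ is \'etale,
$\gamma^*$ lifts uniquely to an $\bar R$-point over $\pi_H(\gamma)$. By uniqueness the lift is
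fixed by the same maps $\sigma_T$. So the torus attached to $\gamma_n$ is $T_n$. The pair $(y,t)$
lifts by Lemma \ref{lem.pi}.

On an asymmetric orbit we lift $a_\beta$ arbitrarily to $R_{F_\beta}$. On a symmetric orbit
$a_\beta$ has trace zero in $F_{\pm\beta}$. So $a_\beta=c-\tau(c)$, where $c\in F_\beta$ and $\tau$
generates $\Gal(F_\beta/F_{\pm\beta})$, and we lift $c$. Doing this for one root in each orbit of
$\Gamma\times\{\pm1\}$ on the indivisible restricted roots, we get $a$-data that are units in
$\bar R$. The $\chi$-data are transported to $F_n$, where they are again $\chi$-data.

The formulas of subsection \ref{sub.Delta} now define a hypercocycle $(V,t)$ over $\bar R$, and
elements $u_\beta\in R_{F_\beta}$. The latter are units, because $D_G(t)$ and the $a_\beta$ are.
These objects specialize to the ones defining $\Delta(\gamma_n,\delta_n)$, both for $n=\infty$ and
for almost all finite $n$. The formulas for $A$ involve only the dual groups, coset representatives
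in $W_F$, and the $\chi_\beta$ viewed as characters of subgroups of $W_F$. Hence the class attached
to $\gamma_n$ is the transport of $A$. The terms $\Delta_{II}$ agree for almost all $n$ by Deligne's
results, and the pairings agree by Lemma \ref{lem.pair}.

Any related pair over $F$ lifts to $R$: first lift $\gamma$, and then lift $\delta$ in the smooth
fiber of $\pi_G$. The last two assertions therefore follow from independence of choices in
characteristic $0$ and from Lemma \ref{lem.int}(1).
\end{proof}

\begin{remark}
Let $p=2$, $G=GL(3)$ and $H=SO(3)$, and let $\gamma_\infty$ lie in an unramified elliptic torus. The
divisible restricted roots come from $H$, and over $F_n$ the sign $(*)$ is $(-1)^n$. So the factors
formed with the old term $\Delta_I$ alternate, and the theorem is false for them.
\end{remark}

We choose the Haar measures on $G(F_n)$ and $G(F)$ to be a fixed multiple of the ones given by an
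invariant form over $R$, and likewise for $H$.

\begin{corollary}\label{cor.lim}
Let $f_n\to f$ on $G$ and $h_n\to h$ on $H$, with uniformly bounded supports, and let
$\gamma\in H'(R)$. Then for almost all $n$
\[
I(\gamma_n,f_n)=I(\gamma_\infty,f),\qquad S(\gamma_n,h_n)=S(\gamma_\infty,h).
\]
\end{corollary}

\begin{proof}
The fiber of $\pi_G$ over the image of $\gamma$ is smooth over $R$ and closed in $G$. On it we have
$\Delta(\gamma_n,\cdot)f_n\to\Delta(\gamma_\infty,\cdot)f$, so Lemma \ref{lem.int}(2) applies. The
factors $|D_G|$ agree because $D_G(\gamma)\in R^\times$. The same argument treats $S$.
\end{proof}

\section{The twisted fundamental lemma}\label{sec.FL}

\subsection{Review of characteristic $0$}
Suppose that $G$ and $H$ are unramified, that $\mathbf a$ is unramified, and that $\xi$ is the
identity on inertia. Let $K\subset G(F)$ be the hyperspecial subgroup determined by our splitting,
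and let $K_H$ be the one determined by a splitting of $H$. Give both volume $1$. Through the Satake
isomorphisms, $\xi$ defines a homomorphism $b$ from the Hecke algebra of $(G(F),K)$ to that of
$(H(F),K_H)$. The same definitions apply over $F_n$.

Over a $p$-adic field of any residual characteristic, $b(f)$ is a transfer of $f$ for every spherical
$f$. This is the theorem of \cite[2.8]{LMW}, as completed in \cite{LW}, applied to the twisted space
$G\theta$ and its hyperspecial subspace $K\theta$. Their integrals are \eqref{eq.usual}. Their factor
\cite[I.6.3]{MW} is \eqref{eq.Delta}, with the central part of $A$ written separately as unramified
characters of $\gamma$ and $\delta$. They assume that $\omega$ is trivial on $Z(G)^\theta$. Here that
is forced by the transformation rule for $\Delta$, since related pairs exist.

\subsection{Passage to characteristic $p$}

\begin{theorem}\label{thm.FL}
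Let $F$ be a local field of any positive characteristic, and let the data be unramified. Then $b(f)$
is a transfer of $f$, for every compactly supported function $f$ on $G(F)$ that is bi-invariant under
$K$.
\end{theorem}

\begin{proof}
The groups have reductive models over the Witt ring of $\mathbb F_q$. For the measure given by a
generating invariant form, $K$ has volume $q^{-\dim G}|G(\mathbb F_q)|$ over each of our fields. So the
measures are chosen as in Corollary \ref{cor.lim}.

The spherical Hecke algebras have bases consisting of the characteristic functions of the sets
$K\lambda(\varpi)K$, with $\lambda$ a dominant $\Gamma$-fixed cocharacter. Let $f_n$ have the same
coordinates as $f$. By Macdonald's formula, the Satake transforms of the basis elements depend only on
$q$ and on the root datum with its Frobenius action. So $b(f_n)$ has the same coordinates as $b(f)$.

Let $g\in G(R)$. In the Cartan decompositions $g_n=k_n\lambda_n(\varpi)k'_n$ the $\lambda_n$ are
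bounded, so they have a single value $\lambda$ for almost all $n$. Taking limits, we get
$g_\infty\in K\lambda(\varpi)K$. Hence $f_n\to f$, and in the same way $b(f_n)\to b(f)$. Lift a given
element of $H'(F)$ to $\gamma\in H'(R)$. For almost all $n$ we have
\[
I(\gamma_\infty,f)=I(\gamma_n,f_n)=S(\gamma_n,b(f_n))=S(\gamma_\infty,b(f)).\qedhere
\]
\end{proof}

\section{Smooth transfer}\label{sec.sm}

\subsection{Levels}\label{sub.lev}
We drop the assumption that the data are unramified. Let $L$ be $G$, $H$, or a standard Levi subgroup of
$H$, and let $E$ be a finite Galois extension splitting $G$ and $H$. Fix a closed embedding
$\rho=\rho_0\oplus\rho_0^\vee$ of the split form of $L$ over $\mathbb Z$ into a general linear group. For
Levi subgroups we use the restriction of the embedding of $H$. Then $L(F_n)$ is a group of matrices over
$E_n$, and we use the following notation, both for $F_n$ and for $F$.
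\begin{enumerate}
\item $-\ell(g)$ is the least valuation of an entry of $\rho(g)$. Thus $\ell(g)=\ell(g^{-1})\ge0$.
\item $K_k$ is the group of elements with $\rho(g)\equiv1\bmod\varpi^k$, for $k\ge1$.
\item $\cX_r$ is the set of elements all of whose eigenvalues have valuation $\ge-r$. It is open, closed,
and stable under stable conjugacy.
\item $\cV_n(l,k)$ is the space of right $K_k$-invariant functions on $L(F_n)$ supported where
$\ell\le l$, and $\cV(l,k)$ is the analogous space over $F$.
\end{enumerate}
Choose coset representatives for $\{\ell\le l\}/K_k$ over $F$ and lift them to $R$. Taking limits shows
that we obtain coset representatives over $F_n$ for almost all $n$. So the spaces $\cV_n(l,k)$ have bases
that converge to a basis of the finite dimensional space $\cV(l,k)$. We use these bases to identify
$\cV_n(l,k)$ with $\cV(l,k)$.

The \emph{level} of a Bernstein component of $L(F_n)$ is the least $k$ such that some irreducible
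representation in it has a nonzero $K_k$-fixed vector. A test function has \emph{level $\le k$},
respectively \emph{level $>k$}, if it lies in the sum of the components with that property. A function
that is right invariant under a conjugate of $K_k$ has level $\le k$. A function of level $>k$ has integral
zero over every coset of every conjugate of $K_k$. Orbital integrals will always be taken at strongly regular
elements.

\begin{proposition}\label{prop.Howe}
Given $r\ge0$ and $k$, there are integers $l$ and $k'$ such that the following hold for all large $n$.
\begin{enumerate}
\item Every element of $\cX_r$ is conjugate in $L(F_n)$ to one with $\ell\le l$.
\item Every function of level $\le k$ on $L(F_n)$ has the same orbital integrals on $\cX_r$ as some element
of $\cV_n(l,k')$.
\end{enumerate}
\end{proposition}

The proof is given in the appendix.

\begin{lemma}\label{lem.count}
For fixed $k$, the number of Bernstein components of $L(F_n)$ of level $\le k$ is bounded independently of
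$n$, for almost all $n$.
\end{lemma}

\begin{proof}
Project the idempotent of $K_k$ to each of these components. We get idempotents whose traces in irreducible
representations are linearly independent. Hence so are their orbital integrals. By the abstract Selberg
principle \cite{BB}, the orbital integrals of an idempotent vanish at elements lying in no compact subgroup,
and in particular outside $\cX_0$. So the number of components is at most $\dim\cV(l,k')$, where $l$ and $k'$
are given by Proposition \ref{prop.Howe} for $r=0$.
\end{proof}

\subsection{Functions of large level}
Let $M$ be a standard Levi subgroup of $H$. Let $\gamma\in M(R)\cap H'(R)$, with $\gamma_\infty$ elliptic in
$M$. The centralizer of $\gamma$ is a torus over $R$, so $\gamma_n$ is elliptic in $M_n$ for almost all $n$.
Let $U_n(j)$ be the group of $F_n$-points of the centralizer on which every algebraic character is congruent to
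$1$ modulo $\varpi^j$.

\begin{lemma}\label{lem.deep}
Let $h_n$ be a function on $H(F_n)$ of level $>k_n$, where $k_n$ tends to infinity. For each sufficiently large
$j$ we have, for almost all $n$,
\[
\int_{U_n(j)}S(\gamma_nt,h_n)\,dt=0.
\]
\end{lemma}

\begin{proof}
Take $j$ so large that, for almost all $n$, the set $\gamma_nU_n(j)$ lies in $H'$, no two of its elements are
stably conjugate, and $|D_H|$ and $|D_M|$ are constant on it. This is possible because $\gamma_\infty\in H'(F)$.

We first descend to $M$. Up to a constant, $S(\gamma_nt,h_n)$ is the normalized stable orbital integral of the
constant term $h_{n,M}$. If a representation of $M(F_n)$ has a vector fixed by $M\cap K_k$, then by the Iwahori
factorization the induced representation has a vector fixed by $K_k$. So an irreducible $\sigma$ in a component of
level $\le k_n$ induces into such a component, and $\tr\sigma(h_{n,M})=0$. By Kazhdan's density theorem
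\cite{K1}, the part of $h_{n,M}$ of level $\le k_n$ has vanishing orbital integrals. Let $h'_n$ be the remaining
part, which has level $>k_n$.

The stable orbital integral is a finite sum of orbital integrals $O(\gamma'_nt,h'_n)$. Here $\gamma'_n$ runs over
the $M(F_n)$-classes in the stable class of $\gamma_n$, and the centralizers are identified in the usual way. If
the lemma fails, then for almost all $n$ one of these terms has nonzero integral over $U_n(j)$. By Proposition
\ref{prop.Howe}(1) we may choose the corresponding $\gamma'_n$ to form a bounded sequence. It is then a point of
$M(R)$ with the same image in $\fc_M$ as $\gamma$. Renaming it $\gamma$, we need only prove that
\begin{equation}\label{eq.av}
\int_{U_n(j)}O(\gamma_nt,h'_n)\,dt=0\qquad\text{for almost all }n.
\end{equation}

For the rest of the proof the groups $K_k$ are those of $M$. Put
\[
Y_n=\{u\gamma_ntu^{-1}:u\in K_1,\ t\in U_n(j)\}.
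\]
We claim that there is a fixed $k$ such that $Y_nK_k=Y_n$ for almost all $n$. If not, then as in the proof of Lemma
\ref{lem.int}(1) we find $w,w'\in M(R)$ with the same limit, such that $w_n\in Y_n$ and $w'_n\notin Y_n$ for almost
all $n$. Write $w=u\gamma tu^{-1}$ with $R$-points $u$ and $t$ as in the definition of $Y_n$. The map
$(u,t)\mapsto u\gamma tu^{-1}$ is smooth at $(u_\infty,t_\infty)$, and $R$ is henselian. So
$w'=u'\gamma t'u'^{-1}$, where $u'$ and $t'$ have the same limits as $u$ and $t$. Then $w'_n\in Y_n$ for almost all
$n$, a contradiction.

Since $k_n\ge k$ for almost all $n$, the claim gives
\[
\int_{M(F_n)}h'_n(g)\,1_{Y_n}(x^{-1}gx)\,dg=0\qquad\text{for all }x\in M(F_n).
\]
Integrate this over $x\in M(F_n)/A_M(F_n)$, where $A_M$ is the split part of the center. Let $Z_n$ be the centralizer
of $\gamma_n$ in $M(F_n)$. For $g\in\gamma_nU_n(j)$, our choice of $j$ shows that $x^{-1}gx\in Y_n$ exactly when
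$x\in Z_nK_1$. This set is compact modulo $A_M(F_n)$, because $\gamma_n$ is elliptic. So Fubini's theorem applies, and
shows that $h'_n$ has integral zero over the set of conjugates of $\gamma_nU_n(j)$. The Weyl integration formula turns
this into \eqref{eq.av}.
\end{proof}

\subsection{A criterion for smooth transfer}

\begin{theorem}\label{thm.crit}
Suppose that there is a constant $c$ with the following property for almost all $n$: every test function on $G(F_n)$
lying in a single Bernstein component has a transfer lying in a sum of at most $c$ Bernstein components of $H(F_n)$.
Then every $f\in C_c^\infty(G(F))$ has a transfer $f^H\in C_c^\infty(H(F))$.
\end{theorem}

\begin{proof}
The function $f$ lies in one of the spaces $\cV(l_0,k_0)$ for $G$. Let $f_n$ be the corresponding functions over $F_n$.
They have level $\le k_0$, and $f_n\to f$. By Lemma \ref{lem.count} and the hypothesis, $f_n$ has a transfer $f_n^H$
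involving a bounded number of components.

List the levels of these components. We get finitely many sequences, each of which either has one value for almost all
$n$ or tends to infinity. Therefore
\[
f_n^H=h_n^0+h_n,
\]
where $h_n^0$ has level $\le k$ for a fixed $k$, and $h_n$ has level $>k_n$ with $k_n$ tending to infinity.

Since $\fc_H\to\fc_G$ is finite, there is $r$ such that $I(\cdot,f)$ vanishes outside $\cX_r\subset H(F)$. By Proposition
\ref{prop.Howe}, $h_n^0$ has the same orbital integrals on $\cX_r$ as some $\phi_n\in\cV_n(l,k')$, with $l$ and $k'$ fixed.
Let $\phi_n^\flat$ be the corresponding element of $\cV(l,k')$.

Consider an element of $H'(F)\cap\cX_r$. After conjugation it is elliptic in a standard Levi subgroup $M$, and we lift it to
$\gamma\in M(R)$. For almost all $n$ the set $\gamma_nU_n(j)$ lies in $\cX_r$, so that for large $j$ and $t\in U_n(j)$
\[
S(\gamma_nt,h_n)=I(\gamma_nt,f_n)-S(\gamma_nt,\phi_n).
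\]
Apply Corollary \ref{cor.lim} and Lemma \ref{lem.int}(1) to $f_n$ and to the finitely many basis elements of $\cV_n(l,k')$. We
find that, for $j$ large and almost all $n$, the right side does not depend on $t$. By Lemma \ref{lem.deep} it is zero. Using
Corollary \ref{cor.lim} once more, we obtain for almost all $n$
\[
I(\gamma_\infty,f)=I(\gamma_n,f_n)=S(\gamma_n,\phi_n)=S(\gamma_\infty,\phi_n^\flat).
\]

Thus any finite number of the linear equations
\[
S(\gamma,\phi)=I(\gamma,f),\qquad\gamma\in H'(F)\cap\cX_r,
\]
have a common solution $\phi\in\cV(l,k')$, namely $\phi_n^\flat$ for a suitable $n$. The space $\cV(l,k')$ is finite dimensional,
so all the equations have a common solution $\phi$. The product of $\phi$ with the characteristic function of $\cX_r$ is a
transfer of $f$.
\end{proof}

\subsection{Classical groups}

\begin{theorem}\label{thm.class}
Let $F$ be a local field of any positive characteristic, let $\mathbf a=1$, and let $(G,\theta)$ be one of the following:
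\begin{enumerate}
\item $GL(N)$, with $\theta$ equal to transpose-inverse, modified by an inner automorphism so as to preserve the standard
splitting;
\item $\Res_{E/F}GL(N)$ for a separable quadratic extension $E/F$, with $\theta$ the composite of the preceding automorphism and
Galois conjugation;
\item a quasi-split group $Sp(2N)$, $SO(2N+1)$ or $U(N)$, with $\theta=1$.
\end{enumerate}
Then, for all elliptic endoscopic data, every $f\in C_c^\infty(G(F))$ has a transfer in $C_c^\infty(H(F))$.
\end{theorem}

The group $H$ is a product of at most two quasi-split symplectic, special orthogonal or unitary groups. Before giving the proof we
recall what is known over the $p$-adic fields $F_n$. Call a function on $H(F_n)$ \emph{symmetric} if it is invariant under the
standard outer automorphism of the even orthogonal factor, when there is one. Parameters are taken up to that automorphism.
\begin{enumerate}
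\item[(a)] The irreducible representations of $G(F_n)$, of $H(F_n)$ and of their Levi subgroups are partitioned into packets indexed
by Langlands parameters. The size of a packet is bounded in terms of $N$.
\item[(b)] Every $f$ has a symmetric transfer $f^H$. For each tempered parameter $\varphi$ of $H$, a linear combination $S_\varphi$ of
the characters in its packet is stable on symmetric functions. Moreover $S_\varphi(f^H)$ is a linear combination of the values at $f$
of the twisted characters of representations with parameter $\xi\circ\varphi$.
\item[(c)] A symmetric function killed by all the $S_\varphi$ has vanishing stable orbital integrals.
\item[(d)] Compose the parameter of a representation with the standard representation of each factor, and restrict to inertia (to the
inertia group of $E_n$ in the unitary cases). We call the result the \emph{type} of the representation. It is the same as the type
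computed from the cuspidal support, and so is constant on Bernstein components.
\end{enumerate}
Statements (a) and (b) are in \cite[Theorems 1.5.1 and 2.2.1]{A} and \cite[Theorems 2.5.1 and 3.2.1]{Mok}. For (d) see \cite{Moe} and
\cite{Xu}.

Statement (c) is a standard consequence of the same theorems. One reduces to a single factor. By induction the constant terms of the
function have vanishing stable orbital integrals. By \cite[I.4]{MW} we may then replace it by a symmetric cuspidal function with the same
stable orbital integrals, whose transfers to all proper endoscopic groups vanish. The endoscopic character identities show that all its
tempered traces are zero, and \cite{K1} applies.

The theorems of Arthur and Mok rest on results supplied in \cite{AG}, and on the twisted weighted fundamental lemma, for which see the recent
preprint \cite{HD}. Nothing else in this paper depends on them.

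\begin{proof}[Proof of Theorem \ref{thm.class}]
We first check that the number of Bernstein components of $H(F_n)$ of a given type is bounded in terms of $N$. A component is determined by a
Levi subgroup, which is a product of general linear groups and classical groups, together with a supercuspidal representation up to unramified
twist. An irreducible representation of the Weil group is determined up to unramified twist by any irreducible constituent of its restriction to
inertia. So there are boundedly many choices on the general linear factors. On a classical factor the parameter is discrete. It is a sum of
tensor products of representations of $SL(2)$ with irreducible representations of the Weil group that are self-dual, or conjugate self-dual in
the unitary case. Each class of unramified twists contains at most two of the latter. So there are boundedly many parameters, and (a) gives the
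bound.

Now let $f$ lie in one Bernstein component of $G(F_n)$. On standard representations, $\xi$ twists the factors of a parameter by fixed characters
and forms their direct sum. So the type of $\xi\circ\varphi$ depends only on that of $\varphi$. Let $\Sigma$ be the set of types for $H$ that are
carried to the type of $f$. Its cardinality is bounded in terms of $N$.

Choose a symmetric transfer $f^H$, and let $h$ be its projection to the components whose type is not in $\Sigma$. Then $h$ is symmetric. If the type
of $\varphi$ lies in $\Sigma$, then $S_\varphi(h)=0$ by (d). If it does not, then $S_\varphi(h)=S_\varphi(f^H)=0$ by (b) and (d). By (c), $f^H-h$ is
again a transfer of $f$. It involves boundedly many components, so Theorem \ref{thm.crit} applies.
\end{proof}

\appendix
\section{A uniform form of Howe's finiteness theorem}

We now prove Proposition \ref{prop.Howe}. For a single field this is a form of Howe's conjecture. The use of displacement in the building follows
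Barbasch and Moy \cite{BM} (see also \cite{He}), and the relation between idempotents used below is modelled on \cite{MS}. Our concern is that the
bounds be independent of $n$, and the word \emph{constant} will include this requirement.

\subsection{Displacement in the building}
Let $\mathcal B$ be the extended building of $L(F_n)$, viewed as a convex subset of that of $L(E_n)$ \cite[2.6]{T}. Its standard apartment $\mathcal A$
is the space of $\Gamma$-fixed real cocharacters of the standard maximal torus. The origin $x_0$ corresponds to the split model over $\mathbb Z$. A fixed
invariant inner product gives a CAT(0) metric $d$.

There is a compact set $\mathcal A_0\subset\mathcal A$, independent of $n$, whose translates by the elements $\lambda(\varpi)$ cover $\mathcal A$. Every point
of $\mathcal B$ can be moved into $\mathcal A_0$. By the Cartan decomposition of $L(E_n)$, each of $\ell(g)$ and $d(x_0,gx_0)$ is at most a constant times the
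other.

\begin{lemma}\label{lem.mid}
There are positive constants $d_0$ and $\epsilon$ with the following property. Let $g\in\mathcal X_r$ and $x\in\mathcal B$, and let $y$ be the midpoint of
$[x,gx]$. If $d(x,gx)>d_0$, then $d(y,gy)\le(1-\epsilon)\,d(x,gx)$.
\end{lemma}

\begin{proof}
Put $a_j=d(x,g^jx)$. By the Cayley-Hamilton theorem, $\rho(g)^j$ is a linear combination of the $\rho(g)^i$ with $0\le i<\dim\rho$, and the coefficients have
valuation $\ge-rj$. So $\ell(g^j)\le(\dim\rho)\ell(g)+rj$. After a conjugation that moves $x$ into $\mathcal A_0$, this gives a constant $c$ such that
\begin{equation}\label{eq.sub}
a_j\le c\,(a_1+j)\qquad(j\ge1).
\end{equation}

The CAT(0) inequality gives $d(y,gy)\le a_2/2$. If the lemma were false, there would be a sequence of triples $(n,g,x)$ along which $a_1\to\infty$ and
$a_2/a_1\to2$. Ptolemy's inequality holds in CAT(0) spaces, by \cite[II.1.11]{BH}. For the points $x$, $gx$, $g^jx$, $g^{j+1}x$ it reads
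\[
a_j^2\le a_1^2+a_{j-1}a_{j+1}.
\]
Together with $a_j\le ja_1$, this shows by induction that $a_j/a_1\to j$ for every $j$. That contradicts \eqref{eq.sub} when $j>c$.
\end{proof}

Iterating the lemma, we find for each $g\in\cX_r$ a point $x$ with $d(x,gx)\le d_0$. After conjugation $x$ lies in $\mathcal A_0$, and then $\ell(g)$ is bounded
by a constant. This proves part (1) of the proposition.

\subsection{Reduction to bi-invariant functions}
We claim that there is a constant $k_1$ such that every irreducible representation in a component of level $\le k$ has a nonzero $K_{k_1}$-fixed vector.

Let $\pi$ be a member of the component with a nonzero $K_k$-fixed vector. Embed it in the representation induced from a supercuspidal representation $\sigma$ of a
standard Levi subgroup $M$, using the standard parabolic subgroup $P$. The Iwasawa decomposition for a special point in $\mathcal A_0$ gives $L(F_n)=P(F_n)C$, with
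$\ell$ bounded on $C$ by a constant integer $l_1$. Evaluate the fixed vector at a point of $C$ where it does not vanish. We see that $\sigma$ has a nonzero vector
fixed by $M\cap K_{k_1}$, where $k_1=k+2l_1$.

Any irreducible representation in the component has an unramified twist of $\sigma$ as a quotient of its Jacquet module, for some parabolic subgroup with Levi factor
$M$. Since $K_{k_1}$ has an Iwahori factorization, Jacquet's lemma proves the claim.

It follows that a function of level $\le k$ lies in the two-sided ideal generated by the idempotent of $K_{k_1}$. Modulo commutators, which have vanishing orbital
integrals, it is therefore bi-invariant under $K_{k_1}$.

\subsection{Reduction of the support}
For $x\in\mathcal B$ let $J_x$ be the intersection of $L(F_n)$ with the Moy-Prasad group $L(E_n)_{x,k_1}$, and let $e_x$ be its idempotent. Then $J_x$ fixes $x$, and we
have $J_{x_0}=K_{k_1}$ and $gJ_xg^{-1}=J_{gx}$. If $y\in[x,z]$, then
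\begin{equation}\label{eq.J}
J_y=(J_y\cap J_x)(J_y\cap J_z).
\end{equation}
To see this, move $x$ and $z$ into $\mathcal A$, and take the Iwahori factorization of $L(E_n)_{y,k_1}$ for the opposite $F_n$-parabolic subgroups defined by $z-x$. The
three components of an $F_n$-point are $F_n$-points. One unipotent component lies in $J_x$, the other in $J_z$, and the Levi component in both. From \eqref{eq.J} we get
$e_xe_ye_z=e_xe_z$.

It remains to treat the functions $e_xge_x$. We may discard those whose support misses $\cX_r$, and so may assume that $g\in\cX_r$. Suppose that $d(x,gx)>d_0$, and let $y$
be the midpoint of $[x,gx]$. Modulo commutators,
\[
e_xge_x=e_xe_{gx}g=e_xe_ye_{gx}g=(e_xe_y)(e_yge_x)\equiv e_yge_xe_y.
\]
The last function is a finite linear combination of functions $e_ygue_y$ with $u\in J_x$.

Consider one of these whose support meets $\cX_r$. By \eqref{eq.J}, $\cX_r$ contains an element $u_1u_2gu$ with $u_1\in J_y\cap J_x$ and $u_2\in J_y\cap J_{gx}$. Its conjugate
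$g'=u_2guu_1$ lies in $\cX_r$ and in $gJ_x$, and $e_ygue_y=e_yg'e_y$. Since $g'x=gx$, the point $y$ is also the midpoint of $[x,g'x]$. So Lemma \ref{lem.mid} gives
\[
d(y,g'y)\le(1-\epsilon)\,d(x,gx).
\]

After finitely many such steps we are left with functions $e_xge_x$ for which $d(x,gx)\le d_0$. By conjugating we may suppose that $x\in\mathcal A_0$. Then $J_x$ contains
$K_{k'}$ for a constant $k'$, and $\ell$ is bounded on $J_xgJ_x$ by a constant $l$. These functions lie in $\cV_n(l,k')$, and part (2) of the proposition is proved.

\begin{thebibliography}{LMW}

\bibitem[A]{A} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, AMS Colloquium Publ. 61, 2013.

\bibitem[AG+]{AG} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'{\i}nguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-packets of classical groups}, arXiv:2410.13504.

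\bibitem[BB]{BB} P. Blanc and J.-L. Brylinski, \emph{Cyclic homology and the Selberg principle}, J. Funct. Anal. 109 (1992).

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BI]{BI} S. Bartling and K. Ito, \emph{Close fields, affine Springer fibers and fundamental lemmas}, arXiv:2603.18574.

\bibitem[BM]{BM} D. Barbasch and A. Moy, \emph{A new proof of the Howe conjecture}, J. Amer. Math. Soc. 13 (2000).

\bibitem[CCH]{CCH} W. Casselman, J. Cely and T. Hales, \emph{The spherical Hecke algebra, partition functions, and motivic integration}, Trans. Amer. Math. Soc. 371 (2019).

\bibitem[D]{D} P. Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

\bibitem[FLN]{FLN} E. Frenkel, R. Langlands and B. C. Ng\^o, \emph{Formule des traces et fonctorialit\'e: le d\'ebut d'un programme}, Ann. Sci. Math. Qu\'ebec 34 (2010).

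\bibitem[GH]{GH} J. Gordon and T. Hales, \emph{Endoscopic transfer of orbital integrals in large residual characteristic}, Amer. J. Math. 138 (2016).

\bibitem[GV]{GV} R. Ganapathy and S. Varma, \emph{On the local Langlands correspondence for split classical groups over local function fields}, J. Inst. Math. Jussieu 16 (2017).

\bibitem[HD]{HD} C. Halleck-Dub\'e, \emph{The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.

\bibitem[He]{He} X. He, \emph{Cocenters of $p$-adic groups, I: Newton decomposition}, Forum Math. Pi 6 (2018).

\bibitem[HL]{HL} G. Henniart and B. Lemaire, \emph{Changement de base et induction automorphe pour $GL_n$ en caract\'eristique non nulle}, M\'em. Soc. Math. Fr. 124 (2011).

\bibitem[K1]{K1} D. Kazhdan, \emph{Cuspidal geometry of $p$-adic groups}, J. Analyse Math. 47 (1986).

\bibitem[K2]{K2} D. Kazhdan, \emph{Representations of groups over close local fields}, J. Analyse Math. 47 (1986).

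\bibitem[KS]{KS} R. Kottwitz and D. Shelstad, \emph{Foundations of twisted endoscopy}, Ast\'erisque 255 (1999).

\bibitem[KS2]{KS2} R. Kottwitz and D. Shelstad, \emph{On splitting invariants and sign conventions in endoscopic transfer}, arXiv:1201.5658.

\bibitem[La]{La} J.-P. Labesse, \emph{Germ expansion for $SL(2)$ in arbitrary characteristics}, arXiv:2507.05003.

\bibitem[LH]{LH} S. D. Li-Huerta, \emph{Close fields and the local Langlands correspondence}, preprint, 2024.

\bibitem[LMW]{LMW} B. Lemaire, C. M\oe glin and J.-L. Waldspurger, \emph{Le lemme fondamental pour l'endoscopie tordue: r\'eduction aux \'el\'ements unit\'es}, arXiv:1506.03383.

\bibitem[LW]{LW} B. Lemaire and J.-L. Waldspurger, \emph{Le lemme fondamental pour l'endoscopie tordue: le cas o\`u le groupe endoscopique non ramifi\'e est un tore}, arXiv:1511.08606.

\bibitem[Moe]{Moe} C. M\oe glin, \emph{Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands}, Contemp. Math. 614 (2014).

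\bibitem[Mok]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem[MS]{MS} R. Meyer and M. Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. reine angew. Math. 647 (2010).

\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progr. Math. 316--317, 2016. Chapter I is arXiv:1401.4569.

\bibitem[St]{St} R. Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).

\bibitem[T]{T} J. Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math. 33, part 1 (1979).

\bibitem[Wa]{Wa} X. G. Wang, \emph{Multiplicative Hitchin fibrations and the fundamental lemma}, preprint, 2024.

\bibitem[Xu]{Xu} B. Xu, \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $Sp(N)$ and $SO(N)$}, arXiv:1504.08364.

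\bibitem[XZ]{XZ} L. Xiao and X. Zhu, \emph{On vector-valued twisted conjugation invariant functions on a group}, in Representations of reductive groups, Proc. Sympos. Pure Math. 101 (2019).

\end{thebibliography}

\end{document}
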